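# Tight lower bounds for multipass linear programming

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine how the number of passes must grow with the dimension for two streaming problems with $n$ constraints and $d$ variables:

- Deciding feasibility of a linear program with $s$ bits of memory takes $\Theta(d\log n/\log s)$ passes, for $(d\log n)^{c_0}\le s\le \sqrt n$ and a suitable constant $c_0$.
- Approximating Chebyshev ($\ell_\infty$) regression within a factor $\alpha\ge 20$ takes $(d/\alpha^2)^{1/3}$ passes, up to logarithmic factors, when the memory is a large polynomial in $d$ and $n$ is a still larger one.

Our contribution is the lower bounds. They show that Clarkson's algorithm and width-reduced multiplicative weights are essentially optimal in passes. To our knowledge, no earlier lower bound for this amount of memory grew with $d$.

Both results come from a game in which two players share the constraints and exchange a limited number of messages. We superimpose many pointer chains on a few variables, in such a way that only one chain affects the answer. For regression, this echoes the overlay idea of Guruswami and Onak.

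## 1 Introduction

A linear program with few variables and very many constraints is a natural task for a streaming algorithm. The constraints arrive one at a time, the algorithm may reread them several times, and its memory should be far smaller than the input. An optimum is determined by at most $d$ constraints, so memory polynomial in $d$ is enough in principle. The question is how many passes it takes to find them.

The known methods pay for the dimension in passes. Clarkson's reweighting pays a factor $d$, and the best reweighted least squares methods for $\ell_\infty$ regression pay $d^{1/3}$. The known multipass lower bounds are proved in dimension two or three and explain neither cost. They leave open that $O(\log n)$ passes and $\mathrm{poly}(d,\log n)$ memory suffice in every dimension.

Our regression construction echoes the work of Guruswami and Onak [GO16] on graph streams. They place many scrambled pointer chasing instances on one vertex set, so that the input is much larger than the set of objects carrying it. They then show that the instances rarely interfere. We bound a similar interference among the chains of one instance, with variables in place of vertices.

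**Our results.** We prove the following bounds for randomized algorithms with $p$ passes.

- For $d\ge7$ and every integer $\ell\ge1$, deciding feasibility with $p\le \ell d/22$ requires $\Omega\big((n/d)^{1/\ell}/(\ell d)^5\big)$ bits of memory.
- For a small constant $c'$, computing an $\alpha$-approximate minimizer of $\|Ax-b\|_\infty$ with $p\le c'(d/(\alpha^2\log n))^{1/3}$ requires $\Omega(n/p^6)$ bits.
- For $\alpha=1+\varepsilon$ with $\varepsilon\le1/16$, the bound $\Omega(n/p^6)$ holds up to $p= c'\min\{(d\log^2(1/\varepsilon)/\log n)^{1/3},\ d/\log n\}$.

All coefficients are integers with $O(\log n)$ bits. We next compare these bounds with earlier work.

**Exact linear programming.** Chan and Chen [CC07] gave multipass algorithms whose pass count is exponential in $d$. Assadi, Karpov and Zhang [AKZ19] adapted Clarkson's method [Cla95] to use $O(\ell d)$ passes and $n^{1/\ell}\mathrm{poly}(d,\log n)$ memory. They also showed that $\ell$ passes require $n^{\Omega(1/\ell)}/\mathrm{poly}(\ell)$ memory in the plane. Related bounds in dimension at most three appear in [CC07, GM08, KLMY19]. The upper and lower bounds on passes thus differed by a factor $d$. We close this gap.

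In high dimension, Dagan, Kur and Shamir [DKS19] proved an $\Omega(d^2)$ memory bound for finding a linear separator in one pass. Bounds on total communication cannot give our results, because two players can solve a linear program with $\mathrm{poly}(d,\log n)$ bits when rounds are unrestricted [VWW20].

**Chebyshev regression.** Christiano et al. [CKM+11] introduced width reduction for maximum flow. Chin et al. [CMMP13] used it to solve $\ell_\infty$ regression to constant accuracy with $\tilde O(n^{1/3})$ weighted least squares computations. Jambulapati, Liu and Sidford [JLS22] improved this to $\tilde O(d^{1/3})$.

The exponent $1/3$ was known to be a barrier in oracle models [Nem94, CJJ+20]. Our bound has no oracle. It covers every iterative method whose iterations can each be carried out in a few passes with $\mathrm{poly}(d,\log n)$ memory.

For a single pass, Woodruff and Yasuda [WY22] obtained a factor $O(\sqrt{d\log n})$. Nearly orthogonal vectors, which we also use, appear in the one-pass lower bounds of [AS15, WY22].

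**Graph streams.** The shortest path bound of [GO16] can be read as a statement about linear programs, and Assadi, Chen and Khanna [ACK19] proved polynomial pass bounds for weighted minimum cut. A graph on $d$ vertices has only $O(d^2)$ edges. Such results therefore say nothing when the memory is a large polynomial in $d$.

**Optimality of our lower bounds.** The feasibility bound is tight in passes up to a constant factor (Corollary 5). The regression bound is tight up to $O(\log^{5/3}n)$ for $\alpha\ge20$ (Theorem 10).

We do not settle the case $\varepsilon=1/\mathrm{poly}(d)$. There our bound is $\tilde\Omega(d^{1/3})$, while interior point methods take $\tilde O(\sqrt d)$ iterations [LS14, GLP+24]. We have not optimized the polynomial factors in the memory bounds.

**Paper organization.** Section 2 defines the communication problems and outlines the argument, and Section 3 collects two lemmas. Section 4 states the communication lower bound and derives the streaming results. Sections 5–7 carry out the three steps of its proof, which Section 8 combines. Section 9 gives the matching regression algorithm.

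## 2 Proof overview and techniques

### 2.1 Streaming and Communication Complexity

A streaming algorithm reads the same sequence in every pass. It has $s\ge1$ bits of memory and free access to random bits. Its output is a function of its final memory and its random bits, and must be correct with probability at least $2/3$. Input entries are integers of absolute value at most $n^4$, where $n\ge2$.

In a *$k$-message protocol*, Bob and Alice alternately send $k$ messages, with Bob first. Message lengths are fixed in advance and may be zero. The players share random coins, and the answer is a function of the coins and the messages. The *cost* is the total length of the messages. We write $R_k(\mathcal X)$ for the least cost of a $k$-message protocol that solves $\mathcal X$ with probability at least $2/3$ on every input.

### 2.2 Communication Problems

**Permutation chasing.** Let $M$ be even. In $\mathsf{CHASE}_{M,k}$ there are permutations $\pi_1,\dots,\pi_k$ of $[M]=\{1,\dots,M\}$. Alice holds those with odd index and Bob those with even index. Put $z_0=1$ and $z_i=\pi_i(z_{i-1})$. The task is to find the parity of $z_k$.

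**Feasibility.** In $\mathsf{FEAS}_{n,d}$ the players together hold at most $n$ linear inequalities in $d$ real variables. They must decide whether the inequalities have a common solution.

**Gap regression.** In $\mathsf{CHEB}_{n,d,\alpha}$ the players together hold at most $n$ affine functions $R_i$ on $\mathbb R^d$, called *residuals*. Both know a threshold $\tau>0$. With $\mathrm{OPT}=\min_x\max_i|R_i(x)|$, they must distinguish $\mathrm{OPT}\le\tau$ from $\mathrm{OPT}>\alpha\tau$.

### 2.3 Lower bounds for FEAS and CHEB

The permutations define $M$ disjoint chains, and only the chain starting at 1 matters. A player cannot tell which of her links belong to it, so she must write a constraint for every link. Giving each pointer its own variable would produce a program with about as many variables as constraints. We instead superimpose all chains on a number of variables far below $M$.

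Every construction needs two properties. The constraints of the true chain must add up to a contradiction when $z_k$ is odd. When $z_k$ is even, a point encoding the true chain must also satisfy the constraints of all other chains.

The argument has three steps, which the body of the paper takes in reverse order.

**Step A: Overlay with small interference.** For regression, we assign random sign vectors of length $q$ to the pointers. This plays the role of the random scrambling in [GO16]. The interference between chains is about $\sqrt{\log M/q}$.

A chain of length $k$ forces a residual of about $1/k$. To get a gap $\alpha$ we therefore need $q\approx\alpha^2k^2\log M$ variables in each layer. This gives $d\approx\alpha^2k^3\log M$. The same balance occurs in Nemirovski's oracle bound [Nem94].

**Step B: Overlay with interference of a known sign.** For exact feasibility, interference may be large provided that it only makes constraints slacker. Placing the pointers on a parabola carries one step of the chase with two variables. This already forces $\Omega(d)$ passes.

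To gain the factor $\ell$, we carry $2\ell-1$ steps with five variables. Each branch of the chase that a player cannot rule out contributes a tangent plane of a saddle surface. The side on which the true point lies depends only on who owns the first step where the branch goes wrong. Alternating convex and concave pieces also underlie the planar bound of [AKZ19].

**Step C: Hardness of the chase.** The regression construction needs injective maps, so we chase permutations. We include a proof of the required bound. It follows the round-by-round argument of Nisan and Wigderson [NW93], in the statistical distance form described by Yehudayoff [Yeh20]. Permutation versions were studied before, for example in [AN21].

## 3 Preliminaries

Entropy and mutual information are measured in nats.

**Lemma 1.** *Let $M\ge2$, $\delta>0$ and $q\ge4\delta^{-2}\ln M$. There are $v_1,\dots,v_M\in\{-1,1\}^q$ with $|\langle v_a,v_b\rangle|\le\delta q$ for all $a\ne b$.*

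*Proof.* Choose the vectors uniformly at random. By Hoeffding's inequality, a given pair fails with probability at most $2e^{-\delta^2q/2}\le2/M^2$. There are fewer than $M^2/2$ pairs. ∎

### 3.1 An information-theoretic lemma

Let $X$ take values in $[M]$. Write $\Delta(X\mid V)$ for the expected total variation distance between the law of $X$ given $V$ and the uniform law. Pinsker's inequality and concavity of the square root give
$$\Delta(X\mid V)\le\sqrt{(\ln M-H(X\mid V))/2}.\tag{1}$$

**Lemma 2.** *Let $\pi$ be a uniformly random permutation of $[M]$. Suppose $I(\pi;V)\le C$, where $1\le C\le M/16$. Then*
$$\frac1M\sum_{a\in[M]}\Delta(\pi(a)\mid V)\le2(C/M)^{1/4}.$$

*Proof.* Let $m=\lceil\sqrt{CM}\rceil$, so that $m\le2\sqrt{CM}\le M/2$. For every $S\subseteq[M]$ of size $m$,
$$\sum_{a\in S}H(\pi(a)\mid V)\ge H(\pi|_S\mid V)\ge H(\pi|_S)-C\ge m\ln(M-m)-C.$$
Hence the average of $\ln M-H(\pi(a)\mid V)$ over $a\in S$ is at most
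$$\frac Cm+\ln\frac M{M-m}\le\frac Cm+\frac{2m}M\le5\sqrt{C/M}.$$
Averaging over $S$ gives the same bound for the average over $[M]$. Now apply (1) and concavity. ∎

## 4 The Main Tool and Its Applications

The streaming bounds all follow from one communication theorem.

**Theorem 3.** *There is a constant $c>0$ such that the following hold for every integer $k\ge1$.*

*(a) If $d\ge7$, $\ell\ge1$ is an integer and $k\le\ell d/11$, then*
$$R_k(\mathsf{FEAS}_{n,d})=\Omega\!\left(\frac{(n/d)^{1/\ell}}{(\ell d)^4}\right).$$

*(b) If $\alpha\ge1$ and $k\le c\,(d/(\alpha^2\log n))^{1/3}$, then $R_k(\mathsf{CHEB}_{n,d,\alpha})=\Omega(n/k^5)$.*

*(c) If $0<\varepsilon\le1/16$ and*
$$k\le c\min\left\{\left(\frac{d\log^2(1/\varepsilon)}{\log n}\right)^{1/3},\ \frac d{\log n}\right\},$$
*then $R_k(\mathsf{CHEB}_{n,d,1+\varepsilon})=\Omega(n/k^5)$.*

**Theorem 4.** *Consider a randomized streaming algorithm with $p\ge1$ passes and $s$ bits of memory.*

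1. *Suppose it decides feasibility of $n$ inequalities in $d\ge7$ variables, and $p\le\ell d/22$ for an integer $\ell\ge1$. Then $s=\Omega\big((n/d)^{1/\ell}/(\ell d)^5\big)$.*
2. *Suppose it finds $x$ with $\|Ax-b\|_\infty\le\alpha\,\mathrm{OPT}$ for $n\times d$ matrices, and $k=4p$ satisfies the hypothesis of Theorem 3(b) or (c). Then $s=\Omega(n/p^6)$. The same holds if it only outputs a number in $[\mathrm{OPT},\alpha\,\mathrm{OPT}]$.*

*Proof.* Let the stream list Bob's rows and then Alice's. Each player runs the algorithm on the rows they hold and sends its memory to the other. This gives a protocol with $2p$ messages and cost $2ps$, after which both players know the output. Theorem 3(a) now gives the first claim.

For the second claim, an estimate of OPT decides the gap problem at once. If the output is a point $x$, each player sends one more bit, saying whether all of their residuals at $x$ are at most $\alpha\tau$ in absolute value. When $\mathrm{OPT}\le\tau$ and the algorithm succeeds, both say yes. When $\mathrm{OPT}>\alpha\tau$, at least one says no. The protocol has at most $4p$ messages and cost at most $4ps$, so Theorem 3(b) or (c) applies. ∎

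For comparison, we use the following result of [AKZ19]. For every integer $1\le\ell\le\log n$, linear programs with $O(\log n)$-bit coefficients can be solved with high probability in $O(\ell d)$ passes and $n^{1/\ell}\mathrm{poly}(d,\log n)$ bits. This covers feasibility, by minimizing the largest violation with one extra variable.

**Corollary 5.** *There is a constant $c_0$ such that, for $d\ge7$ and $(d\log n)^{c_0}\le s\le\sqrt n$, the optimal number of passes for deciding feasibility with $s$ bits is $\Theta(d\log n/\log s)$.*

*Proof.* Take $\ell=\lfloor\log n/(2\log s)\rfloor\ge1$, so that $n^{1/\ell}\ge s^2$. By Theorem 4, an algorithm with at most $\ell d/22$ passes needs $\Omega(s^2/(d^6\log^5n))$ bits. This exceeds $s$ when $c_0$ is large. For the upper bound, apply [AKZ19] with $\ell=\lceil2\log n/\log s\rceil$. ∎

## 5 Step 1: Communication Complexity of Permutation Chasing

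**Lemma 6.** *For even $M$ and $k\ge1$, we have $R_k(\mathsf{CHASE}_{M,k})\ge M/(12k)^4$.*

*Proof.* Draw the permutations independently and uniformly. By averaging over the coins, it suffices to consider a deterministic protocol of cost $C$ that succeeds with probability at least $2/3$ on this distribution. A silent protocol succeeds with probability $1/2$, so $C\ge1$. Suppose that $C<M/(12k)^4$.

Let $\Pi_j$ be the $j$-th message. It is sent by the player who does *not* hold $\pi_j$. Define
$$V_j=(\Pi_1,\dots,\Pi_j,\ z_0,\dots,z_{j-1}),\qquad \Delta_j=\Delta(z_j\mid V_j).$$
Fixing a prefix of the messages and a prefix of the pointers imposes separate conditions on the two inputs. The inputs therefore stay independent under any such conditioning.

The first message depends only on Bob's input, so $\Delta_1=0$. For $j\ge2$ we have $V_j=(V_{j-1},z_{j-1},\Pi_j)$, and we use independence twice:

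- Given $(V_{j-1},z_{j-1})$, the message $\Pi_j$ and the pointer $z_j$ are determined by different players. Hence they are independent.
- Given $V_{j-1}$, the pointer $z_{j-1}$ is determined by the holder of $\pi_{j-1}$. Hence it is independent of $\pi_j$.

It follows that the law of $z_j$ given $V_j$ equals the law of $\pi_j(a)$ given $V_{j-1}$, taken at $a=z_{j-1}$.

The distance of this law from uniform is a function of $a$ and $V_{j-1}$ with values in $[0,1]$. Replacing $z_{j-1}$ by an independent uniform $a$ changes its expectation by at most $\Delta_{j-1}$. Thus
$$\Delta_j\le\Delta_{j-1}+\frac1M\sum_{a\in[M]}\Delta(\pi_j(a)\mid V_{j-1}).$$

The pointers $z_0,\dots,z_{j-2}$ are independent of $\pi_j$, and the messages have at most $C$ bits. So $I(\pi_j;V_{j-1})\le C$, and Lemma 2 gives
$$\Delta_k\le2k(C/M)^{1/4}<1/6.$$
The answer is a function of $V_k$. It equals the parity of $z_k$ with probability at most $1/2+\Delta_k<2/3$, a contradiction. ∎

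## 6 Step 2: Reduction to Feasibility

**Lemma 7.** *Let $\ell,D\ge1$, $r=2\ell-1$ and $k=rD$. Without communicating, the players can turn an instance of $\mathsf{CHASE}_{M,k}$ into a system of inequalities that is feasible if and only if $z_k$ is even. The system has $5D+2$ variables and at most $3DM^\ell$ inequalities. Its coefficients are integers of absolute value at most $4M^{4\ell}$.*

The construction uses two families of affine functions. For $a\in[M]$ and $u\in\mathbb R^2$, define
$$e_a(u)=u^{(2)}-2a\,u^{(1)}+a^2,\qquad U(a)=(a,a^2).$$
This is the usual lifting to a parabola, and $e_a(U(b))=(a-b)^2$.

For a word $h$ with symbols $h_1,\dots,h_{r-1}\in[M]$, define
$$X(h)=\sum_{j=1}^{r-1}M^{r-1-j}h_j,\qquad Y(h)=\sum_{j=1}^{r-1}(-1)^jM^{r-1-j}h_j.$$
Any symbols $h_0$ or $h_r$ are ignored here, and both sums are zero if $r=1$. Let $P(h)=(X(h),Y(h),X(h)Y(h))$. For $y\in\mathbb R^3$, let
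$$L_h(y)=y^{(3)}-Y(h)\,y^{(1)}-X(h)\,y^{(2)}+X(h)Y(h).$$

**Lemma 8.** *For all words $h$ and $g$, we have $L_h(P(h))=0$ and $|L_h(P(g))|\le M^{2r-2}$. If $j$ is the first position in $\{1,\dots,r-1\}$ where $h$ and $g$ differ, then*
$$(-1)^jL_h(P(g))\ge1.$$

*Proof.* Expanding gives
$$L_h(P(g))=(X(h)-X(g))\,(Y(h)-Y(g)).$$
Each factor has absolute value below $M^{r-1}$, which proves the first two claims.

In each factor, position $j$ contributes at least $M^{r-1-j}$ in absolute value. All later positions together contribute at most $M^{r-1-j}-1$. So both factors are nonzero integers. The first has the sign of $h_j-g_j$, and the second has the sign of $(-1)^j(h_j-g_j)$. ∎

*Proof of Lemma 7.* The variables are $u_0,\dots,u_D\in\mathbb R^2$ and $y_1,\dots,y_D\in\mathbb R^3$. Split the chase into $D$ blocks of $r$ steps, so that position $j$ of block $t$ uses $\pi_{(t-1)r+j}$. In each block, one player holds all the odd positions. Call that player the *leader* and the other the *follower*.

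- A *leader word* of block $t$ is a sequence $(h_0,\dots,h_r)$ with $h_j=\pi_{(t-1)r+j}(h_{j-1})$ for all odd $j$. There are $M^\ell$ of them.
- A *follower word* is a sequence $(h_1,\dots,h_{r-1})$ satisfying this relation for all even $j$ with $2\le j\le r-1$. There are $M^{\ell-1}$ of them.

Each player can list their own words. Put $K=2M^{2r}$. The system is
$$
\begin{aligned}
e_1(u_0)&\le0, &&&&(2)\\
e_{h_r}(u_t)&\le K\,e_{h_0}(u_{t-1})+M^2L_h(y_t) &&\text{for each leader word $h$ of block $t$,}&&(3)\\
L_h(y_t)&\le0 &&\text{for each follower word $h$ of block $t$,}&&(4)\\
e_a(u_D)&\ge1 &&\text{for each odd }a\in[M].&&(5)
\end{aligned}
$$
Alice takes the inequalities (2) and (5), which do not depend on the input.

There are $D(M^\ell+M^{\ell-1})+M/2+1\le3DM^\ell$ inequalities. Since $|X|,|Y|\le2M^{r-1}$, every coefficient and constant term is at most $4M^{2r+2}=4M^{4\ell}$ in absolute value.

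Let $g^t=(z_{(t-1)r},\dots,z_{tr})$ be the true word of block $t$. It is a leader word, and deleting its two end symbols gives a follower word.

*Suppose $z_k$ is odd.* In any solution, (3) and (4) for the true word give
$$e_{z_{tr}}(u_t)\le K\,e_{z_{(t-1)r}}(u_{t-1}).$$
Starting from (2), induction yields $e_{z_k}(u_D)\le0$. This contradicts (5), so the system is infeasible.

*Suppose $z_k$ is even.* Set $u_t=U(z_{tr})$ and $y_t=P(g^t)$. Then (2) and (5) hold.

Consider a follower word $h$. If it agrees with $g^t$, then $L_h(y_t)=0$. Otherwise it first differs from $g^t$ at an odd position, because each even symbol is determined by the preceding one. Lemma 8 then gives (4).

Now consider a leader word $h$. The left side of (3) is at most $M^2$. There are three cases.

- If $h=g^t$, both sides of (3) are zero.
- If $h_0\ne g^t_0$, the right side is at least $K-M^{2r}\ge M^2$.
- If $h_0=g_0^t$ and $h\ne g^t$, the first difference is at an even position, which lies in $\{2,\dots,r-1\}$. By Lemma 8, the right side is at least $M^2$.

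So (3) holds in all cases, and the system is feasible. ∎

## 7 Step 3: Reduction to Chebyshev Regression

**Lemma 9.** *Without communicating, the players can reduce $\mathsf{CHASE}_{M,k}$ to gap regression with $(k+1)q$ variables and at most $(k+1)M$ residuals. The coefficients are integers of absolute value at most $k+2$. The gap can be made*

*(i) any $\alpha\ge1$, if $q\ge36\alpha^2(k+2)^2\ln M$;*

*(ii) $1+\varepsilon$ for $0<\varepsilon\le1/16$, if $q\ge36B^2\ln M$, where $B=\lfloor k/\ln(1/(4\varepsilon))\rfloor+1$.*

*Proof.* Let $\delta=1/(3\alpha(k+2))$ in case (i) and $\delta=1/(3B)$ in case (ii). Fix public vectors $v_1,\dots,v_M$ from Lemma 1. The variables are $x_0,\dots,x_k\in\mathbb R^q$. Write
$$\sigma_{i,a}=\langle v_a,x_i\rangle.$$
The *canonical point* is $x_i=v_{z_i}/q$. At this point,
$$\sigma_{i,z_i}=1,\qquad|\sigma_{i,a}|\le\delta\quad\text{for }a\ne z_i.\tag{6}$$

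In both constructions, the holder of $\pi_i$ writes one *link residual* for each $a\in[M]$. Alice writes the remaining residuals, which do not depend on the input. The total is $1+kM+M/2\le(k+1)M$.

Since $\pi_i$ is a bijection, $a\ne z_{i-1}$ implies $\pi_i(a)\ne z_i$. Hence a link off the true chain involves only the small values in (6).

*Case (i).* The residuals are
$$\sigma_{0,1}-1,\qquad\sigma_{i-1,a}-\sigma_{i,\pi_i(a)}\quad(i\in[k],\ a\in[M]),\qquad\sigma_{k,a}\quad(a\text{ odd}).$$
Set $\tau=2\delta$. If $z_k$ is even, the canonical point shows that $\mathrm{OPT}\le\tau$.

If $z_k$ is odd, then $\sigma_{k,z_k}$ is a residual, and at every point
$$-(\sigma_{0,1}-1)+\sum_{i=1}^k(\sigma_{i-1,z_{i-1}}-\sigma_{i,z_i})+\sigma_{k,z_k}=1.$$
One of these $k+2$ terms is at least $1/(k+2)$. So $\mathrm{OPT}\ge1/(k+2)>\alpha\tau$.

*Case (ii).* The residuals are
$$\sigma_{0,1}-2,\qquad(B+1)\sigma_{i-1,a}-B\sigma_{i,\pi_i(a)}\quad(i\in[k],\ a\in[M]),\qquad2\sigma_{k,a}\quad(a\text{ odd}).$$
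Since $B\le k+1$, the coefficients are as claimed. Set $\tau=1$.

Suppose $z_k$ is even. At the canonical point, the first residual is $-1$ and the links of the true chain equal $1$. Every other residual has absolute value at most $(2B+1)\delta\le1$. Thus $\mathrm{OPT}\le1$.

Suppose $z_k$ is odd, and that some point has all residuals at most $1+\varepsilon$ in absolute value. Put $\gamma_i=1+\varepsilon-\sigma_{i,z_i}$. The first residual, the true links and the residual $2\sigma_{k,z_k}$ give, respectively,
$$\gamma_0\le2\varepsilon,\qquad B\gamma_i\le(B+1)\gamma_{i-1},\qquad\gamma_k\ge1/2.$$
But $k/B<\ln(1/(4\varepsilon))$, so $\gamma_k\le2\varepsilon e^{k/B}<1/2$. This is a contradiction. The minimum defining OPT is attained, so $\mathrm{OPT}>1+\varepsilon$. ∎

## 8 Proof of Main Tool (Theorem 3)

*Proof.* Every correct protocol sends at least one bit, so we may ignore parameters for which the claimed bound is $O(1)$. Unused variables and trivial rows can be added freely.

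For (a), let $D=\lfloor(d-2)/5\rfloor$. Then $d/11\le D\le d/3$. Put $k'=(2\ell-1)D$, so that $k\le k'\le\ell d$. We may assume $(n/d)^{1/\ell}\ge4$.

Let $M$ be the largest even integer with $3DM^\ell\le n$. Then $M\ge(n/d)^{1/\ell}/2$ and $4M^{4\ell}\le n^4$. By Lemma 7, a $k$-message protocol for $\mathsf{FEAS}_{n,d}$ solves $\mathsf{CHASE}_{M,k'}$ with at most $k'$ messages. Lemma 6 shows that its cost is at least $M/(12\ell d)^4$.

For (b) and (c), we may assume $n\ge4(k+1)$. Let $M$ be the largest even integer with $(k+1)M\le n$, so that $M=\Omega(n/k)$. Let $q=\lfloor d/(k+1)\rfloor$.

The hypothesis of Lemma 9(i) holds once $d$ exceeds a constant multiple of $\alpha^2k^3\log n$. In case (ii) we have $B\le2k/\ln(1/\varepsilon)+1$. Its hypothesis therefore holds once $d$ exceeds a constant multiple of
$$\left(\frac{k^3}{\log^2(1/\varepsilon)}+k\right)\log n.$$
For small $c$, these conditions follow from the assumptions of (b) and (c), respectively. Lemmas 6 and 9 then give a cost of at least $M/(12k)^4=\Omega(n/k^5)$. ∎

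## 9 A Matching Algorithm for Chebyshev Regression

We finish by checking that the dependence on $d$ and $\alpha$ in Theorem 4 is attained. The method is not new. It combines width reduction [CKM+11, CMMP13] with the row selection of [WY22], much as [JLS22] combines acceleration with Lewis weights. We give the analysis to cover the streaming model and large $\alpha$.

**Theorem 10.** *For $\alpha\ge20$ and $d\le n$, a deterministic algorithm finds an $\alpha$-approximate minimizer of $\|Ax-b\|_\infty$ in*
$$O\!\left(1+(d/\alpha^2)^{1/3}\log^{4/3}n\right)$$
*passes, using $\mathrm{poly}(d,\log n)$ bits of memory.*

*Proof.* Write the residuals as $R_i(x)=\langle c_i,(x,1)\rangle$ with $c_i\in\mathbb Z^{d+1}$.

*Selecting rows.* In the first pass, maintain a set $S$ of rows. Add row $i$ unless
$$\langle c_i,y\rangle^2\le\sum_{j\in S}\langle c_j,y\rangle^2\qquad\text{for all }y\in\mathbb R^{d+1}.\tag{7}$$
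At the end of the pass, (7) holds for every row.

To bound $m=|S|$, track the product of the nonzero eigenvalues of $G=\sum_{j\in S}c_jc_j^{\top}$. An added row in the range of $G$ at least doubles this product. Any other added row multiplies it by the row's squared distance from the range. These squared distances multiply to the Gram determinant of independent integer vectors, which is at least 1. Thus $2^{m-d-1}\le n^{O(d)}$, and $m=O(d\log n)$.

Let $E_0=\min_x\sum_{j\in S}R_j(x)^2$. By (7), we have $\mathrm{OPT}^2\le E_0\le m\,\mathrm{OPT}^2$, and a minimizer is a $\sqrt m$-approximation. So assume $\alpha<\sqrt m$ and $E_0>0$.

Try in parallel all powers of two between $\sqrt{E_0/m}$ and $2\sqrt{E_0}$ as a scale for the residuals. For one of them, the rescaled optimum satisfies $1/2<\mathrm{OPT}\le1$. We analyze that run. All runs stop at the step bound proved below, and a last pass selects the best output.

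*The iteration.* Set
$$\rho=\lceil(m\alpha)^{1/3}\rceil,\qquad\Lambda=\ln(8mn),\qquad T=\lceil6\rho\Lambda/\alpha\rceil.$$
Then $20\le\alpha\le\rho\le2\sqrt m$. Start with weights $w_i=1$, and let $W=\sum_iw_i$ denote their current sum. Each step finds the minimum-norm minimizer $x$ of
$$Q(x)=\sum_iw_iR_i(x)^2+\frac Wm\sum_{j\in S}R_j(x)^2.$$
Let $E=Q(x)$. The step then takes one of two forms.

- *Width step.* If some $|R_i(x)|>\rho$, add $W/m$ to the weight of one such row.
- *Progress step.* Otherwise record $x$ and multiply each $w_i$ by $1+\lfloor|R_i(x)|\rfloor/\rho$.

After $T$ progress steps, output the average of the recorded points.

*Number of steps.* Evaluating $Q$ at an optimum gives $E\le2W$. Also $E$ never decreases, and initially $E\ge nE_0/m\ge n/(4m)$.

A width step multiplies $W$ by $1+1/m$. By Cauchy–Schwarz, a progress step multiplies it by at most $1+\sqrt2/\rho$. After $J$ width steps and at most $T$ progress steps, we therefore have
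$$\ln W\le\ln n+1.5\,T/\rho+J/m.\tag{8}$$

Consider a width step on row $i$. Since $x$ minimizes the quadratic $Q$, inequality (7) gives, for every $x'$,
$$Q(x')\ge E+\frac Wm\big(R_i(x')-R_i(x)\big)^2.$$
The step adds at least $(W/m)R_i(x')^2$ to the objective at $x'$. The new minimum is therefore at least
$$E+\frac{W\rho^2}{2m}\ge E\left(1+\frac{\rho^2}{4m}\right).$$
Combine this with $E\le2W$, inequality (8), and $\ln(1+y)\ge y/2$ for $0\le y\le1$. We get
$$\left(\frac{\rho^2}8-1\right)\frac Jm\le\ln(8m)+\frac{1.5\,T}\rho.$$
As $\rho\ge20$, this implies
$$\frac Jm\le\frac9{\rho^2}\left(\ln(8m)+\frac{1.5\,T}\rho\right).\tag{9}$$
Hence $J+T=O((m/\alpha^2)^{1/3}\log n)$.

*Accuracy.* Inequalities (8) and (9) give $\ln W\le\Lambda+1.6\,T/\rho$. Let $x^1,\dots,x^T$ be the recorded points. Since $1+y\ge2^y$ on $[0,1]$, every row satisfies
$$\frac1T\sum_{t=1}^T|R_i(x^t)|\le1+\frac\rho T\log_2W\le3.4+\frac\alpha4\le\frac\alpha2.$$
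By convexity, the output has all residuals at most $\alpha/2<\alpha\,\mathrm{OPT}$ in absolute value.

*Passes and memory.* We store $S$ and a log of the steps. The weight of a row can be recomputed from this log when the row arrives. Each step uses one pass to form the normal equations and one to find a largest residual.

The weights are rationals with a common denominator dividing $(\rho m)^{J+T}$. So they, the normal equations and the iterates all have $\mathrm{poly}(d,\log n)$ bits. Substituting $m=O(d\log n)$ into the step bound completes the proof. ∎
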